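# Exact Power Laws for the Gaps and the Return Probability of the Fibonacci Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Fibonacci chain at every nonzero modulation, we prove that the number of spectral gaps wider than $g$ and the time-averaged return probability are each asymptotic to a constant times a power. The relative error is itself a power, so there is no log-periodic oscillation.

---

A particle on the Fibonacci chain has a Cantor spectrum, and many of its properties are expected to follow power laws. For spectra of this kind, Geisel, Ketzmerick and Petschel found a power law in the level spacings and a decay $t^{-D_2}$ of temporal correlations [1]. Piéchon, Benakli and Jagannathan [2] solved the approximate renormalisation group of Niu and Nori [3], which applies at strong modulation. They obtained, as fixed points, a return probability $t^{-D_2}$ and a density of gap widths $g^{-(1+D_F)}$, where $D_F$ is the Hausdorff dimension of the spectrum. Rigorous work has since used the exact trace map [4–6]. Damanik, Gorodetski and Yessen [7] showed that the spectrum of the on-site chain is a dynamically defined Cantor set at every coupling. This gives such laws up to bounded factors, which could oscillate as they do for the middle-third set. Renewal theory [8] removes the oscillation under a non-lattice hypothesis, but gives no rate. At weak coupling, Leclerc [9] proved that the trace map is nonlinear in a suitable sense, and deduced a power upper bound on the Fourier transform of the density of states.

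The aim here is to prove both laws of [2] as asymptotic equalities with a power-saving error, at every modulation, for the hopping chain and for the on-site chain. To our knowledge, the limits were not known to exist at all modulations, and a power saving was not known at any. The proof has three main steps. We compute in closed form the first Birkhoff coefficient of a 2-cycle of the trace map, which Leclerc [9] showed to be nonzero at weak coupling. We then determine the size of the temporal distance function of the trace map at every scale, using a form of the Anosov cocycle [9,10]. Finally we prove an estimate of Dolgopyat type [11]. The usual version needs more smoothness than the spectrum has, so we work at scales set by the temporal distance itself, an idea due to Tsujii and Zhang [12].

We consider
$$(H\phi)_j=t_{j+1}\phi_{j+1}+t_j\phi_{j-1}+V_j\phi_j .$$
In the hopping chain, $V_j=0$ and $t_j$ takes two distinct positive values $t_w,t_s$ according to the Fibonacci sequence. In the on-site chain, $t_j=1$ and $V_j$ takes the values $V\ne0$ and $0$. Let $\Sigma$ be the spectrum, $\mu$ the density of states measure, and $\omega=(\sqrt5-1)/2$. The traces $X_n(E)$ of the transfer matrices over the approximants of period $F_n$ obey [4]
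$$X_{n+1}+X_{n-2}=X_nX_{n-1},\qquad K=X_n^2+X_{n-1}^2-X_{n+1}X_{n-2},\tag{1}$$
where $K$ is constant. The initial triple $\ell(E)=(X_1,X_0,X_{-1})$ and the invariant are
$$\begin{aligned}&\ell=(E/t_w,\ E/t_s,\ t_w/t_s+t_s/t_w),&&K=(t_w/t_s+t_s/t_w)^2&&\text{(hopping)},\\&\ell=(E-V,\ E,\ 2),&&K=4+V^2&&\text{(on-site)}.\end{aligned}$$
In both cases $K>4$. Two steps of (1) define an analytic, area-preserving map $R$ of the smooth surface $S_K$ of triples with invariant $K$. Its pressure is
$$P(\sigma)=\lim_{n\to\infty}\frac1n\ln\sum_{R^nz=z}|\lambda_n(z)|^{-\sigma},$$
where $\lambda_n(z)$ is the expanding eigenvalue of $DR^n(z)$. The exact counterparts of the equations for the exponents in [2] are
$$P(D_F)=0,\qquad \omega^4e^{P(-D_2)}=1 .$$

**Theorem.** *For either chain, $0<D_2\le D_F<1$, and there is $\eta>0$ such that the following hold.*

*(a) There is $c'>0$ such that, as $t\to\infty$,*
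$$\frac1t\int_0^t\Big|\int e^{-iEt'}d\mu(E)\Big|^2dt'=c'\,t^{-D_2}\big(1+O(t^{-\eta})\big).$$

*(b) Let $I$ be an interval that meets $\Sigma$ and has its endpoints outside $\Sigma$. As $g\to0$, the number $N_I(g)$ of gaps in $I$ wider than $g$ satisfies*
$$N_I(g)=c_K\,\mathcal H^{D_F}(\Sigma\cap I)\,g^{-D_F}\big(1+O(g^{\eta})\big).$$
*Here $\mathcal H^{D_F}$ is Hausdorff measure, and $c_K>0$ depends only on $K$.*

Below, $C$, $c>0$, $\theta<1$ and a small Hölder exponent $\gamma>0$ may change from line to line. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. We use three known facts.

(i) An energy $E$ lies in $\Sigma$ if and only if the forward orbit of $\ell(E)$ is bounded [5,13].

(ii) A forward orbit either escapes, with $|X_n|\to\infty$ uniformly near its starting point, or stays bounded by the larger of $4+\sqrt K$ and its initial entries. This is a form of Sütő's criterion [5]. Indeed, (1) forces escape once $|X_n|,|X_{n-1}|>2$ and $|X_n|\ge|X_{n-2}|$. If that never happens, any $|X_n|>2$ is either smaller than $|X_{n-2}|$, or has both neighbours in $[-2,2]$ and is at most $4+\sqrt K$.

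(iii) The set $\Lambda\subset S_K$ of points with bounded two-sided orbit is a locally maximal, topologically mixing, hyperbolic Cantor set [6]. For such a set, the stable and unstable line fields $E^s,E^u$ and the holonomies are $C^{1+\gamma}$, and there are Markov partitions into arbitrarily small disjoint boxes [14].

We first describe the spectrum exactly. The next lemma was proved for the on-site chain in [7]. We give a short argument that covers both chains.

**Lemma 1.** *The line $\ell$ is transversal to the stable manifolds of $\Lambda$.*

*Proof.* No orbit in $\Lambda$ has $y_n=|X_n|\ge2$ for all $n$. For such an orbit,
$$y_{n+1}+y_{n-2}\ge y_ny_{n-1}\ge y_n+y_{n-1},$$
so $y_{n+1}-y_{n-1}$ is nondecreasing. By boundedness it vanishes, and both inequalities are equalities. Then $y_n\equiv2$ and $X_{n+1}=X_{n-2}$, which gives $K=4$.

Passing to limit orbits, we get $\liminf|X_n(E)|<2$ for every $E\in\Sigma$. On a band of the $n$th approximant, $X_n(E(k))=2\cos k$. Spreading the Bloch phase $k$ evenly over the bonds shows that $|E'(k)|\le2\max_j t_j/F_n$. Hence $|X_n'|\ge cF_n\sqrt{4-X_n^2}$ on the bands, and $X_n'(E)$ is unbounded. A tangency would force $X_n'(E)\to0$. ∎

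Fix a fine Markov partition for $R$, with boxes $Q_a$. All words in the letters $a$ are taken admissible. By (ii), bounded forward orbits starting in a compact set approach $\Lambda$ uniformly. So the non-escaping points of a box are exactly those on local stable leaves. We widen the boxes slightly, so that their two stable sides consist of escaping points.

Choose an unstable segment across each $Q_a$. Let $\mathcal C_a$ be its intersection with $\Lambda$, and $J_a$ the convex hull of $\mathcal C_a$ in the segment. Applying $R$ and sliding along stable leaves defines an expanding $C^{1+\gamma}$ Markov map $f$ of $\mathcal C=\bigsqcup_a\mathcal C_a$ [14]. A word $w=a_0\dots a_n$ gives an inverse branch $\psi_w:J_{a_n}\to J_{a_0}$, and these branches have bounded distortion. The function $r=\ln|f'|$ is cohomologous to $\tau=\ln\|DR|_{E^u}\|$, and $P(\sigma)$ is the pressure of $-\sigma r$.

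By Lemma 1 and the inclination lemma, for some $n_0$ the set $R^{n_0}\ell(\Sigma)$ lies on finitely many arcs, each crossing a box transversally to the stable leaves. Thus $\Sigma$ is a finite union of *pieces* $h(\mathcal C_{a_0})$, where the maps $h:J_{a_0}\to\mathbb R$ are $C^{1+\gamma}$ embeddings with disjoint images. The measure $\mu$ is described as follows; for the on-site chain compare [7,15].

**Lemma 2.** *There is a measure $m$ on $\mathcal C$, of full support, such that the restriction of $\mu$ to $h\psi_w(\mathcal C_{a_n})$ is $\omega^{2(n_0+n)}$ times the image of $m|_{\mathcal C_{a_n}}$.*

*Proof.* It suffices to show that the mass of this set is $\omega^{j}m_a$, where $j=2(n_0+n)$, $a=a_n$, and $m_a$ depends only on $a$.

For $K>4$, every point of $S_K$ is the trace triple of a pair $(M_1,M_0)$ in $SL(2,\mathbb R)$. These pairs form a principal $PGL(2,\mathbb R)$ bundle under conjugation [16]. Choose a continuous section over $Q_a$ and put $M_{k+1}=M_{k-1}M_k$. The rotation angle of $M_k$, lifted continuously, is locally constant where $|X_k|>2$. For large $k$ it is therefore constant on each stable side of $Q_a$. Let $\pi n_k(a)$ be the absolute difference of these two values.

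The set in question is the part of $\Sigma$ in an energy interval that $R^{n_0+n}\ell$ maps across $Q_a$. On this interval the transfer matrices of orders $j+1$ and $j$ are continuously conjugate to the chosen pair. The rotation angle of a transfer matrix advances by $\pi$ across each band. So the interval contains $n_k(a)$ bands of the approximant of order $j+k$, and its mass is
$$\lim_k n_k(a)/F_{j+k}=\omega^j\lim_k n_k(a)/F_k.\qquad∎$$

We now turn to the nonlinearity of $R$. Let $\kappa>4$ solve $\kappa^2-3\kappa=K$, and let $\alpha\neq\beta$ satisfy $\alpha+\beta=\alpha\beta=\kappa$. The sequence $X_{2n}=\alpha$, $X_{2n+1}=\beta$ solves (1) and gives a fixed point $O\in\Lambda$ of $R$. By Moser's theorem [17], there are analytic coordinates near $O$ in which
$$R(u,v)=(\lambda u,\ v/\lambda),\qquad\lambda=\lambda(uv),\quad|\lambda(0)|>1.$$

**Lemma 3.** *For every $K>4$, $\lambda'(0)\ne0$.*

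*Proof.* Put $\xi=\lambda^{1/2}$ and $\zeta=\xi+1/\xi$. Expand $X_0$ and $X_1$ in $u,v$, and group the monomials $u^iv^j$ by $k=i-j$. This gives $X_n=\sum_k\alpha_k\xi^{kn}$ for even $n$ and $X_n=\sum_k\beta_k\xi^{kn}$ for odd $n$. If $u,v=O(\delta)$, then $\alpha_k,\beta_k=O(\delta^{|k|})$. For the two parities of $n$, the recursion becomes
$$\beta_k\xi^{\pm2k}+\alpha_k\xi^{\mp k}=\sum_j\alpha_j\beta_{k-j}\,\xi^{\pm j}.\tag{2}$$

For $k=1$ and for $k=-1$, subtracting the two equations gives $\zeta\beta_k=(1+\beta)\alpha_k+O(\delta^3)$. Since $X_0,X_1$ are local coordinates at $O$, the ratios $\alpha_1/u$ and $\alpha_{-1}/v$ do not vanish there. We may therefore choose $(u,v)$ with $\alpha_1=\alpha_{-1}=\delta$. Then $|uv|\asymp\delta^2$ and $\beta_{-1}=\beta_1+O(\delta^3)$. Put
$$J=\zeta\alpha_1\beta_1=(1+\beta)\delta^2+O(\delta^4),\qquad\bar\kappa=\alpha_0+\beta_0 .$$

The case $k=0$ of (2) gives $\alpha_0\beta_0=\bar\kappa-J+O(\delta^4)$. The case $k=1$ gives
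$$\beta_1\big[(1-\alpha_2)\xi^{\pm2}-\alpha_0\big]+\alpha_1\big[(1-\beta_2)\xi^{\mp1}-\beta_0\xi^{\pm1}\big]=O(\delta^5).$$
From now on we drop terms $O(\delta^4)$. The vanishing of the determinant of this system reads
$$\lambda+1+\lambda^{-1}=2\bar\kappa-J+(\kappa+\alpha)\alpha_2+(\kappa+\beta)\beta_2 .\tag{3}$$
At $\delta=0$ we get $\lambda+\lambda^{-1}=2\kappa-1$ and $\zeta^2=2\kappa+1=(1+\alpha)(1+\beta)$.

Put $G=(2\kappa+1)(2\kappa-3)$. The case $k=2$ is
$$\beta_2(\lambda^{\pm2}-\alpha)+\alpha_2(\lambda^{\mp1}-\beta\lambda^{\pm1})=J\xi^{\pm1}/\zeta ,$$
with solution
$$\alpha_2=\frac{J(2\kappa+\alpha)}{2\kappa G},\qquad\beta_2=\frac{J(2\kappa+\beta)}{2\kappa G}.$$
The last two terms of (3) therefore add up to $J(4\kappa-1)/G$.

The $k=0$ component of the invariant in (1) is
$$\begin{aligned}K&=\bar\kappa^2-3\alpha_0\beta_0+2(\alpha_1^2+\beta_1^2)-\alpha_1\beta_1(\xi^3+\xi^{-3})\\&=\bar\kappa^2-3\bar\kappa+J\Big[5-2\kappa+\frac{2\kappa+4}{2\kappa+1}\Big].\end{aligned}$$
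Hence $\bar\kappa-\kappa=J(4\kappa^2-10\kappa-9)/G$. Substituting in (3),
$$\lambda+\lambda^{-1}=2\kappa-1+\frac{4(K-4)}{G}\,J+O(\delta^4).\tag{4}$$
The coefficient of $J$ is positive for $K>4$. ∎

The coefficient in (4) vanishes at $K=4$, as expected, since the trace map is then a factor of a linear map.

To spread this nonlinearity over all scales, identify $\Lambda$ with its two-sided symbolic sequences. A *rectangle through a word* $w$ consists of four points $z_{ij}=p_i\,w\,x_j$, where $p_0,p_1$ are pasts and $x_0,x_1$ are futures. Its temporal distance is
$$\Delta=\sum_{n\in\mathbb Z}\ \sum_{i,j=0}^1(-1)^{i+j}\,\tau(R^nz_{ij}).$$
This sum is unchanged by shifting the rectangle or by adding a Hölder coboundary to $\tau$. Let $d(w)$ be the maximum of $|\Delta|$ over rectangles through $w$. Extending a word on either side cannot increase $d$.

**Lemma 4.** *For all words $u,w,v$, with $w$ nonempty, and all letters $a$,*
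$$0<d(uwv)\le C\theta^{|u|+|v|}d(w),\qquad d(w)\le C\,d(wa).\tag{5}$$

*Proof.* Let $w$ occupy the times $0\le n<N$, and write $z_n=R^nz_{00}$. Put $\varepsilon=\varepsilon(w)=\exp(-\sum_{0\le n<N}\tau(z_n))$. Up to a bounded factor this depends only on $w$, and $\varepsilon(uw)\asymp\varepsilon(u)\varepsilon(w)$.

For $n\geq N$ the stable sides of the rectangle have length $O(\varepsilon\theta^{n-N})$, because area is preserved. For $n<0$ the unstable sides have length $O(\varepsilon\theta^{|n|})$. Since $\tau$ is Lipschitz, these times contribute $O(\varepsilon)$ to $\Delta$.

For the remaining times, lift $R$ to the smooth map $\hat R$ on tangent lines, and lift $z\in\Lambda$ to $\hat z=(z,E^u(z))$. Then $\tau(z)=\hat\tau(\hat z)$ with $\hat\tau$ smooth. The cocycle $D\hat R$ over $\Lambda$ is hyperbolic, being triangular with $DR$ on the base and a contraction on the fibre. In a chart over the box visited at time $n$, set
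$$U_n=\hat z_{01}-\hat z_{00},\qquad S_n=\hat z_{10}-\hat z_{00},\qquad W_n=\hat z_{11}-\hat z_{10}-\hat z_{01}+\hat z_{00},$$
with all four points taken at time $n$. These vectors are $O(\rho_n)$, where $\rho_n=\theta^n+\theta^{N-n}$, and $|U_n||S_n|\le C\varepsilon$. Taylor's formula gives
$$W_{n+1}=D\hat R\,W_n+D^2\hat R(U_n,S_n)+O\big(\rho_n(|W_n|+\varepsilon)\big).\tag{6}$$
The same formula, with $\hat\tau$ in place of $\hat R$, gives the $n$th term of $\Delta$.

By hyperbolicity, a solution of $Y_{n+1}=D\hat R\,Y_n+g_n$ on $[n_1,n_2]$ obeys
$$|Y_n|\le C\Big(\theta^{n-n_1}|Y_{n_1}|+\theta^{n_2-n}|Y_{n_2}|+\sum_k\theta^{|n-k|}|g_k|\Big).\tag{7}$$
Within a bounded time of $0$ or of $N$, one pair of sides has length $O(\varepsilon)$, so $W_n=O(\varepsilon)$ there. Apply (7) to (6) on $[n_1,N-n_1]$, with $n_1$ fixed and large enough to absorb the term $\rho_n|W_n|$. We obtain $W_n=O(\varepsilon)$ for all $0\le n<N$.

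Let $\mathfrak a_n$ be the signed area spanned by the projections of $U_n$ and $S_n$ to the surface. Area preservation gives $\mathfrak a_{n+1}=\mathfrak a_n+O(\varepsilon\rho_n)$. Hence $\mathfrak a_n=\mathfrak a+O(\varepsilon\rho_n)$, where $\mathfrak a$ is the value at $n=\lfloor N/2\rfloor$.

Choose vectors $e^u\in E^u$ and $e^s\in E^s$ spanning unit signed area. Let $\hat e^u,\hat e^s$ be their images under the derivative of the $C^{1+\gamma}$ map $z\mapsto\hat z$. Then
$$D^2\hat R(U_n,S_n)=\mathfrak a\,B(z_n)+O(\varepsilon\rho_n^\gamma),\qquad B=D^2\hat R(\hat e^u,\hat e^s),$$
and $B$ is Hölder on $\Lambda$. The equation $Y(Rz)=D\hat R\,Y(z)+B(z)$ has a Hölder solution, obtained by summing the stable components over the past and the unstable component over the future. Applying (7) to $W_n-\mathfrak aY(z_n)$ shows that this difference is $O(\varepsilon\rho_n^\gamma)$. Summing over $n$, we find
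$$\Delta=\mathfrak a\,A(w)+O(\varepsilon),\qquad A(w)=\sum_{0\le n<N}A_0(z_n),\tag{8}$$
where $A_0=D\hat\tau\,Y+D^2\hat\tau(\hat e^u,\hat e^s)$ is Hölder.

Up to $O(1)$, the sum $A(w)$ depends only on $w$, and $A(uw)=A(u)+A(w)+O(1)$. We always have $|\mathfrak a|\le C\varepsilon$. For long $w$, we also have $|\mathfrak a|\ge c\varepsilon$ when the two pasts and the two futures separate within a bounded distance of $w$. Therefore
$$\varepsilon(w)\big(c|A(w)|-C\big)\le d(w)\le C\varepsilon(w)\big(1+|A(w)|\big).\tag{9}$$

We claim that $A_0(O)\ne0$. Let $o$ be the letter of $O$. Take $w=o^N$ and $p_0=x_0=o^\infty$. Fix $p_1,x_1\ne o^\infty$ so close to $o^\infty$ that the rectangle stays in Moser's chart for $0\le n\le N$. We may use the Euclidean metric of that chart, since a change of metric adds a coboundary to $\tau$.

At each corner $u=O(\varepsilon)$. The product $uv$ vanishes at three corners, and $|uv|\asymp\varepsilon$ at $z_{11}$. Apply the derivative of $(u,v)\mapsto(\lambda^Nu,\lambda^{-N}v)$ to a vector $(1,y)\in E^u$. This gives, at each corner,
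$$\sum_{0\le n<N}\tau=N\ln\lambda(0)+2N\,\frac{\lambda'(0)}{\lambda(0)}\,uv-\tfrac12\ln(1+y^2)+O(N^2\varepsilon^2).$$
The slope $y$ vanishes at $z_{00}$ and $z_{01}$, and its values at $z_{10}$ and $z_{11}$ differ by $O(\varepsilon)$. By Lemma 3, $|\Delta|\asymp N\varepsilon$ for large $N$. Comparison with (8) proves the claim.

Now append to any $w$ a connecting word and a bounded number of letters $o$. We can make $|A|$ exceed any prescribed constant in this way, while $\varepsilon$ changes by a bounded factor. Since $d$ does not increase under extension, (9) improves to
$$d(w)\asymp\varepsilon(w)\big(1+|A(w)|\big).$$
Each added letter changes $A$ by $O(1)$, and $\varepsilon(u)\le C\theta^{|u|}$. This yields (5). ∎

Lemma 4 produces cancellation in the transfer operator
$$L_su(x)=\sum_{fy=x}e^{-sr(y)}u(y),\qquad s=\sigma+ib .$$
It acts on functions on $\mathcal C$ with a small Hölder exponent, whose norm we write $\|u\|$.

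**Lemma 5.** *For $\sigma$ in a compact interval and $|b|\ge b_1>0$, there are $C$, $C_1$ and $\vartheta<1$ such that*
$$\|L_s^nu\|_\infty\le C(1+|b|)^{C_1}\big(\vartheta e^{P(\sigma)}\big)^n\|u\| .$$

*Proof.* The spectral radius of $L_s$ is less than $e^{P(\sigma)}$, unless $e^{ibr}$ is a constant times a multiplicative Hölder coboundary [18, Ch. 4]. In that case $b\Delta\in2\pi\mathbb Z$ for all rectangles. This is impossible, because $0<d(w)\to0$ as $|w|\to\infty$. By compactness, it remains to treat large $|b|$.

Identify $\mathcal C$ with its one-sided sequences. Write $x\wedge y$ for the longest common prefix of $x$ and $y$, and $r_N$ for Birkhoff sums of $r$. For $x,y$ with the same first letter and a word $v$ of length $N$, put
$$\Phi_v(x,y)=r_N(vx)-r_N(vy).$$
Define $\Phi_p$ for an infinite past $p$ as a limit. Then $\Phi_p-\Phi_{p'}$ is, up to sign, the temporal distance of a rectangle through $x\wedge y$.

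Fix a past $p_a$ and a point $x_a\in\mathcal C_a$ for each letter. Add to $r$ the coboundary $k-k\circ f$, where $k(x)=\Phi_{p_a}(x,x_a)$ on $\mathcal C_a$. After this change $\Phi_{p_a}=0$, so
$$|\Phi_p(x,y)|\le d(x\wedge y),\qquad|\Phi_{pv}(x,y)-\Phi_v(x,y)|\le C\theta^Nd(x\wedge y).\tag{10}$$

By the Ruelle–Perron–Frobenius theorem [18], $e^{-P(\sigma)}L_s$ is conjugate to an operator $M$ of the form
$$M^Nu(x)=\sum_{|v|=N}\pi_v(x)u_v(x),\qquad u_v(x)=e^{-ibr_N(vx)}u(vx).$$
The conjugating function and its reciprocal have norm $O(|b|)$. The weights $\pi_v$ are positive and sum to one. Since $d(w)\ge C^{-|w|}$, they satisfy $\pi_v(x)/\pi_v(y)=\exp O(d(x\wedge y)^\gamma)$. Let $M_0$ be the operator with $b=0$ and $\nu$ its invariant Gibbs measure, and let $\|\cdot\|_2$ be the norm of $L^2(\nu)$. The constants below are independent of $N$, $b$ and $\sigma$.

Partition $\mathcal C$ into *cells*, the maximal cylinders $[w]$ with $|b|d(w)\le1$. By (5), a cell has $|b|d(w)\ge c$ and $|w|\le C\ln|b|$. Define
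$$\mathcal Du(x)=\sup\Big\{\frac{|u(x)-u(y)|}{(|b|\,d(x\wedge y))^{\gamma}}:\ y\ne x\text{ in the cell of }x\Big\}.$$
If $x$ and $y$ share a cell, so do $vx$ and $vy$. Hence (5) and (10) give
$$\mathcal DM^Nu\le CM_0^N|u|+C\theta^{\gamma N}M_0^N\mathcal Du,$$
and therefore
$$\|\mathcal DM^Nu\|_2^2\le C\|u\|_2^2+C\theta^{2\gamma N}\|\mathcal Du\|_2^2.\tag{11}$$

We show next that, for all $N$ beyond a fixed $N_0$,
$$\|M^Nu\|_2^2\le(1-c)\|u\|_2^2+C\theta^{2\gamma N}\|\mathcal Du\|_2^2.\tag{12}$$
The difference $\|u\|_2^2-\|M^Nu\|_2^2$ is the integral of the variance
$$\mathcal V(x)=\tfrac12\sum_{v,v'}\pi_v(x)\pi_{v'}(x)\,|u_v(x)-u_{v'}(x)|^2 .$$
For $x,y$ in a cell $[w]$ we have $u_v(y)=e^{ib\Phi_v(x,y)}u_v(x)+O(\theta^{\gamma N}\mathcal Du(vx))$. Subtracting the same relation for $v'$ gives
$$\begin{aligned}\big|e^{ib(\Phi_v-\Phi_{v'})(x,y)}-1\big|^2|u(vx)|^2\le{}&4|u_v(x)-u_{v'}(x)|^2+4|u_v(y)-u_{v'}(y)|^2\\&+C\theta^{2\gamma N}\big(\mathcal Du(vx)^2+\mathcal Du(v'x)^2\big).\end{aligned}\tag{13}$$

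Fix $x$ and $v$, and extend $v$ to a past $p$. Choose pasts $p_0,p_1$ and points $x_0,x_1\in[w]$ whose rectangle attains $d(w)$. Its temporal distance is a signed sum of the four numbers $(\Phi_p-\Phi_{p_i})(x,x_j)$. So one of these has modulus at least $d(w)/4$.

Let $v'$ share its last $l$ letters with this $p_i$, and let $y$ share its first $|w|+l$ letters with this $x_j$. By (5) and (10), $(\Phi_v-\Phi_{v'})(x,y)$ differs from the chosen number by at most $C(\theta^l+\theta^N)d(w)$. For a fixed large $l$ and for $N\ge N_0\ge l$, it follows that
$$c\le|b(\Phi_v-\Phi_{v'})(x,y)|\le2 .$$
These words $v'$ have total weight $\sum\pi_{v'}(x)\ge c$. These points $y$ fill a fraction at least $c$ of the cell, by the Gibbs property.

Multiply (13) by $\pi_v(x)\pi_{v'}(x)$ and sum over $v,v'$. Then average over $y\in[w]$ and integrate over $x\in[w]$. Since the weights at $x$ and $y$ are comparable,
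$$c\int_{[w]}M_0^N|u|^2\,d\nu\le\int_{[w]}\mathcal V\,d\nu+C\theta^{2\gamma N}\int_{[w]}M_0^N(\mathcal Du)^2\,d\nu .$$
Summing over the cells proves (12).

By (11) and (12), for a fixed large $N$ the operator $M^N$ contracts $\|u\|_2^2+(c/2C)\|\mathcal Du\|_2^2$ by the factor $1-c/2$. Intermediate iterates are bounded by (11). This quantity is initially at most $C\|u\|^2$. Finally, every cell has measure at least $|b|^{-C}$, so $\|u\|_\infty\le|b|^{C}(\|u\|_2+\|\mathcal Du\|_2)$. ∎

Both parts of the theorem reduce to one kind of series. Fix a piece $h(\mathcal C_{a_0})$, a letter $a$ and a number $q>0$. Let $\chi$ be a finite nonzero positive measure on pairs $x,y\in\mathcal C_a$ with $|x-y|\ge c$. Put
$$Z(s)=\sum_{n\ge0}Z_n(s),\qquad Z_n(s)=q^n\sum_{w=a_0\dots a_n,\ a_n=a}\ \int|h\psi_wx-h\psi_wy|^s\,d\chi .$$
Define $s_0$ by $qe^{P(s_0)}=1$, and let $\nu_0$ be the positive eigenmeasure of $L_{s_0}$.

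**Lemma 6.** *The series $Z$ converges for $\sigma>s_0$. It continues meromorphically to a half-plane $\sigma\ge s_0-\eta$, with polynomial growth in $b$. Its only pole there is a simple pole at $s_0$. The residue is $\int_{\mathcal C_{a_0}}|h'|^{s_0}d\nu_0$ times a positive constant independent of $h$ and $a_0$.*

*Proof.* Bounded distortion gives $Z_n(\sigma)\asymp(qe^{P(\sigma)})^n$ for large $n$, which proves convergence.

Take $k=\lfloor n/2\rfloor$ or $k=\lfloor n/2\rfloor+1$. Write $\psi_w=\psi_u\psi_v$, where $v$ consists of the last $k+1$ letters of $w$. The derivative of $h\psi_u$ is constant on $\psi_v(J_a)$ up to a factor $1+O(\theta^k)$. With $H_s=|h'|^s\mathbf 1_{\mathcal C_{a_0}}$, we get
$$Z_n(s)=q^n\sum_v\int|\psi_vx-\psi_vy|^s\,(L_s^{n-k}H_s)(\psi_vx)\,d\chi+O\big(|s|\theta^k(qe^{P(\sigma)})^n\big).\tag{14}$$
Here $\|H_s\|\le C(1+|s|)$ and $\sum_v|\psi_vx-\psi_vy|^\sigma\le Ce^{kP(\sigma)}$. For $|b|\ge b_1$ and $\sigma$ close to $s_0$, Lemma 5 now gives $|Z_n(s)|\le C(1+|b|)^{C}\theta^n$. This provides the continuation and the growth bound away from the real axis.

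Near $s_0$, analytic perturbation theory [18] gives
$$L_s^j=\lambda_s^j\Pi_s+O\big((\vartheta/q)^j\big),\qquad\vartheta<1,$$
where $\Pi_s$ has rank one and $\lambda_\sigma=e^{P(\sigma)}$. On a small disc about $s_0$, (14) becomes $Z_n=(q\lambda_s)^n\Gamma_k(s)+O(\theta^n)$, where
$$\Gamma_k(s)=\lambda_s^{-k}\sum_v\int|\psi_vx-\psi_vy|^s\,(\Pi_sH_s)(\psi_vx)\,d\chi .$$
Compare the two choices of $k$ for the same $n$. After shrinking the disc, we see that $\Gamma_k$ converges geometrically to a holomorphic function $\Gamma_\infty$. Thus
$$Z(s)-\frac{\Gamma_\infty(s)}{1-q\lambda_s}$$
is holomorphic on the disc.

We have $P'(s_0)<0$. Also $\Gamma_\infty(s_0)>0$, because $Z_n(s_0)\asymp1$. The piece enters $\Gamma_\infty(s_0)$ only through $\Pi_{s_0}H_{s_0}$, which is $\int H_{s_0}d\nu_0$ times a fixed positive function. ∎

We also need the classical Tauberian theorem of Landau. Let $\mathcal N$ be nondecreasing, and suppose that $\int_1^\infty x^{-s}d\mathcal N(x)$ converges for $\sigma>s_1>0$. Suppose that it continues to $\sigma\ge s_1-\eta>0$ with polynomial growth, and that its only pole there is a simple pole at $s_1$ with residue $\varrho$. Then, for some $\eta'>0$,
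$$\mathcal N(x)=\frac{\varrho}{s_1}\,x^{s_1}+O(x^{s_1-\eta'}).\tag{15}$$
To see this, apply Perron's formula to a $k$-fold primitive of $\mathcal N$, with $k$ large, and shift the contour to $\sigma=s_1-\eta$. Then take $k$th differences with step $\pm x^{1-\eta/(k+1)}$ and use monotonicity.

*Proof of the theorem.* We begin with the gaps. Call *primary* the finitely many gaps of $\mathcal C_a$ that separate the sets $\psi_{aa'}(J_{a'})$. Each gap inside a piece is, in exactly one way, the image under some $h\psi_w$ of a primary gap. The set $\Sigma\cap I$ is a finite union of sets $h\psi_w(\mathcal C_a)$, which may themselves be used as pieces.

So, up to finitely many terms, the sum $\sum g^s$ over the gaps in $I$ is a finite sum of series $Z$. In these series $q=1$, and $\chi$ is the point mass at the endpoints of a primary gap. The pole is at $s_0=D_F$. The gaps have finite total length, so $D_F<1$.

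By Bowen's formula [14,19], $D_F$ is the Hausdorff dimension of $\mathcal C$, and $\mathcal H^{D_F}$ is positive and finite on $\mathcal C$. By change of variables it is an eigenmeasure of $L_{D_F}$, so it is proportional to $\nu_0$. Moreover
$$\int_{\mathcal C_{a_0}}|h'|^{D_F}d\mathcal H^{D_F}=\mathcal H^{D_F}\big(h(\mathcal C_{a_0})\big).$$
The total residue is therefore $\mathcal H^{D_F}(\Sigma\cap I)$ times a positive constant that depends only on $K$. Now (15), with $x=1/g$, gives (b).

For (a), consider
$$\mathcal E(s)=\iint|E-E'|^s\,d\mu(E)\,d\mu(E').$$
Pairs in different pieces contribute an entire function that is bounded in vertical strips. Classify the other pairs by their longest common word; the diagonal has measure zero. By Lemma 2, they contribute $\omega^{4n_0}$ times a finite sum of series $Z$ with $q=\omega^4$. Here $\chi$ is $m\times m$, restricted to pairs in $\mathcal C_a$ whose second letters differ.

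The pole is at $s_0=-D_2$. Since $\mathcal E(0)$ is finite, $D_2>0$. Since $\mathcal E(-\sigma)$ is finite for $\sigma<D_2$, the energy criterion for dimension [19] gives $D_2\le D_F$.

Write $\hat\mu(t)=\int e^{-iEt}d\mu(E)$. For $0<\sigma<D_2$, the Fourier formula for the Riesz energy [20] is
$$\int_0^\infty|\hat\mu(t)|^2\,t^{s-1}dt=\Gamma(s)\cos(\pi s/2)\,\mathcal E(-s).$$
The prefactor has polynomial growth in vertical strips and is positive at $s=D_2$. The part of the integral over $[0,1]$ is holomorphic and bounded near the line $\sigma=D_2$. Replace $s$ by $1-s$, and apply (15) to $\mathcal N(t)=\int_1^t|\hat\mu|^2$ with $s_1=1-D_2$. This gives (a). ∎

Part (b) has two direct consequences. Take $I\supset\Sigma$, write $N=N_I$ and $c_*=c_K\mathcal H^{D_F}(\Sigma)$, and decrease $\eta$ so that $\eta<D_F$. First, the gap density predicted in [2] holds even in windows of vanishing relative size. For $\delta g=g^{1+\eta/2}$,
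$$N(g)-N(g+\delta g)=c_*D_F\,g^{-(1+D_F)}\,\delta g\,\big(1+O(g^{\eta/2})\big).$$
Second, the spectrum is Minkowski measurable. Its $\epsilon$-neighbourhood has length
$$2\epsilon+\int_0^{2\epsilon}N(g)\,dg=\frac{c_*}{1-D_F}\,(2\epsilon)^{1-D_F}\big(1+O(\epsilon^\eta)\big).$$

The true chain is more regular here than the approximation of [2]. In that scheme, with $\rho=t_w/t_s$, the stable gaps have widths proportional to $(\rho/2)^i\rho^{2j}$ and multiplicities $2^{i+1}\binom{i+j}{i}$. By Stirling's formula, their counting function has jumps of relative size $|\ln g|^{-1/2}$, which rules out a power saving. At values such as $\rho=1/8$, the widths lie in a geometric progression and the normalised count has no limit. By (b), at most $O(g^{-D_F+\eta})$ gaps of the true chain can share a width $g$. The nonlinear term (4), which constant shrinking factors omit, lifts the degeneracies.

In conclusion, the power laws for the gap widths and the return probability hold at every modulation, with constant amplitudes and power-saving errors. The small gaps are distributed along the spectrum according to Hausdorff measure. The proof gives no explicit value of $\eta$, and we do not claim that $\eta$ is uniform in the modulation.

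---

[1] T. Geisel, R. Ketzmerick and G. Petschel, Phys. Rev. Lett. **66**, 1651 (1991); R. Ketzmerick, G. Petschel and T. Geisel, Phys. Rev. Lett. **69**, 695 (1992).

[2] F. Piéchon, M. Benakli and A. Jagannathan, Phys. Rev. Lett. **74**, 5248 (1995); arXiv:cond-mat/9502068.

[3] Q. Niu and F. Nori, Phys. Rev. Lett. **57**, 2057 (1986).

[4] M. Kohmoto, L. P. Kadanoff and C. Tang, Phys. Rev. Lett. **50**, 1870 (1983); S. Ostlund, R. Pandit, D. Rand, H. J. Schellnhuber and E. D. Siggia, Phys. Rev. Lett. **50**, 1873 (1983).

[5] A. Sütő, Commun. Math. Phys. **111**, 409 (1987).

[6] M. Casdagli, Commun. Math. Phys. **107**, 295 (1986); D. Damanik and A. Gorodetski, Nonlinearity **22**, 123 (2009); S. Cantat, Duke Math. J. **149**, 411 (2009). The last covers all $K>4$.

[7] D. Damanik, A. Gorodetski and W. Yessen, Invent. Math. **206**, 629 (2016).

[8] S. P. Lalley, Acta Math. **163**, 1 (1989); M. Kesseböhmer and S. Kombrink, arXiv:1012.5399 and arXiv:1211.7333.

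[9] G. Leclerc, *Fourier decay of equilibrium states and the Fibonacci Hamiltonian*, arXiv:2507.23731.

[10] S. Hurder and A. Katok, Publ. Math. IHÉS **72**, 5 (1990).

[11] D. Dolgopyat, Ann. of Math. **147**, 357 (1998); F. Naud, Ann. Sci. École Norm. Sup. **38**, 116 (2005).

[12] M. Tsujii and Z. Zhang, Ann. of Math. **197**, 115 (2023).

[13] D. Damanik and A. Gorodetski, *The spectrum and the spectral type of the off-diagonal Fibonacci operator*, arXiv:0807.3024.

[14] J. Palis and F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations* (Cambridge, 1993), Ch. 4 and Appendices 1–2.

[15] D. Damanik and A. Gorodetski, Geom. Funct. Anal. **22**, 976 (2012).

[16] W. M. Goldman, Geom. Topol. **7**, 443 (2003).

[17] J. Moser, Commun. Pure Appl. Math. **9**, 673 (1956).

[18] W. Parry and M. Pollicott, Astérisque **187–188** (1990).

[19] K. Falconer, *Techniques in Fractal Geometry* (Wiley, 1997).

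[20] P. Mattila, *Fourier Analysis and Hausdorff Dimension* (Cambridge, 2015), Ch. 3.
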